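\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ki}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\Wt}{\widetilde W}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ev}[1]{\langle#1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Dirac's Rule and Geometric Quantization]{Dirac's Commutator Rule
Determines\\ Geometric Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

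\begin{abstract}
Assuming only Dirac's commutator rule, I prove that a matrix quantization of
polynomial size of a compact symplectic manifold describes finitely many
particles. If it is nondegenerate and too small for two particles, then the
product rule follows, with a sharp error. If its size is of the order given by
Weyl's law, and the manifold is prequantizable, then it is a finite direct sum
of geometric quantizations, up to $O(\hbar)$.
\end{abstract}

\maketitle

\section{Introduction}
Dirac's rule says that quantization turns Poisson brackets into commutators.
On a compact symplectic manifold $\M$, of dimension $2n$, matrices cannot do
this exactly \cite{g-m}, so the rule has to be read as
\begin{equation}
[Q(f),Q(g)] = -i\hbar\,Q(\{f,g\}) + O(\hbar^2).
\label{dirac}
\end{equation}
The mathematical theories of quantization also have a second rule,
\begin{equation}
Q(f)Q(g) = Q(fg) + O(\hbar).
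\label{product}
\end{equation}
For geometric quantization this is a theorem \cite{bms}, and for deformation
quantization it is part of the definition. It is what makes an index theorem
available, and so it underlies Hawkins' identification \cite{haw1} of the formal
quantization belonging to a geometric one.

The converse question is whether a concrete quantization has to be geometric.
Ioos, Kazhdan and Polterovich \cite{ikp} proved this, up to $O(\hbar)$, for the
two-dimensional sphere and torus with Hilbert spaces of less than twice the
expected dimension, and they conjectured a uniqueness statement for general
$\M$. Their axioms include a strong form of Eq.~\eqref{product}. However,
Eq.~\eqref{dirac} is a statement about Lie algebras alone, and it is the Lie
algebra that is being approximated in the matrix regularizations of
\cite{bhss}. It does not imply Eq.~\eqref{product}: the observables
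$Q(f)\otimes1+1\otimes Q(f)$ of two particles satisfy the first rule and violate
the second.

My purpose is to show that this example points to the real obstruction. Suppose
that $Q$ takes values in $d\times d$ Hermitian matrices, is bounded as
$\hbar\to0$, and satisfies Eq.~\eqref{dirac}. I assume nothing about products,
positivity, locality, or the existence of an expansion in $\hbar$.

If $d=o(\hbar^{-(k+1)n})$, then every state of the classical limit consists of
at most $k$ weighted points of $\M$ (Thm.~\ref{particles}). Now suppose that $Q$
is nondegenerate, which means that it has no asymptotically trivial part. If
$d=o(\hbar^{-2n})$, then the product rule holds, once the weight of the particle
is taken into account, with the error
\[
O\bigl(\hbar^2d^{1/n}\bigr)
\]
(Thm.~\ref{product.thm}). This order is sharp. When $d=O(\hbar^{-n})$, it is
exactly the error in Eq.~\eqref{product}. In that case, if $\M$ is
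prequantizable, $Q$ is unitarily equivalent up to $O(\hbar)$ to a finite direct
sum of rescaled Toeplitz quantizations of vector bundles and their conjugates
(Thm.~\ref{main.thm}). In particular, on a K\"ahler manifold the index formula of
\cite{haw1} gives the exact size of every such solution of Eq.~\eqref{dirac}.

The idea is to count states. A failure of the product rule of size
$\eta\gg\hbar$, when magnified by $\eta^{-1}$, turns out to contain a second
particle, whose Planck constant is $\hbar/\eta$. This multiplies the dimension
by $(\eta/\hbar)^n$.

Several ingredients are borrowed. Weighted configurations of points are the
point vortex orbits of Marsden and Weinstein \cite{m-w}, and the principle that
finite-dimensional coadjoint orbits of diffeomorphism groups have finite support
goes back to Kirillov \cite{kir}. The use of invariance to exclude derivatives is
in the spirit of Buhovsky and Ostrover \cite{b-o}. The Gaussian operators are
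von Neumann's \cite{vn}, and the quantization of vector bundles by idempotents
is as in \cite{haw2}.

I do not classify the quantizations with several particles beyond their
classical limits. Nor do I consider equivalence to higher order than $\hbar$.

\section{Geometric Quantization}
\label{geometric}
Throughout, $(\M,\omega)$ is a compact, connected symplectic manifold of
dimension $2n>0$. Integrals are taken with the Liouville measure $\omega^n/n!$.
Write $\bar f$ for the mean of $f$, and $\g$ for the Lie algebra of real smooth
functions of mean zero. Write $\norm f_s$ for the $\C^s$ norm.

The facts in this section are needed only for examples and in
Sec.~\ref{comparison}. Suppose that $\M$ is prequantizable, with prequantum line
bundle $L$. If $\M$ is K\"ahler, let $\Hi_N$ be the space of holomorphic
sections of $L^{\otimes N}$. In general, let it be the kernel of the
Spin$^c$ Dirac operator twisted by $L^{\otimes N}$. The Toeplitz operator
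$T_N(f)$ is the compression to $\Hi_N$ of multiplication by $f$. This makes sense
for continuous matrix valued $f$, and $T_N$ is unital, positive and contractive
on such functions. With $h=1/N$, and the appropriate sign convention for the
bracket, smooth scalar functions satisfy
\begin{gather}
\begin{aligned}
T_N(f)T_N(g)&=T_N(fg)+O(h),\\
[T_N(f),T_N(g)]&=-ih\,T_N(\{f,g\})+O(h^2),
\end{aligned}\label{toeplitz}\\
\tr T_N(f)=(2\pi h)^{-n}\Bigl(\int_\M f+o(1)\Bigr).
\label{weyl}
\end{gather}
See \cite{bms} for the K\"ahler case and \cite{m-m1,m-m2} for the general one.

Let $p\in M_m[\C^\infty(\M)]$ be a Hermitian projection. The spectral projection
$\tilde p$ of $T_N(p)$ for eigenvalues above $\frac12$ equals $T_N(p)+O(h)$. Let
$\Hi_N^p$ be its range, and let $T_N^p(f)$ be the compression of
$T_N(f)\otimes1$ to $\Hi^p_N$. Since $[\tilde p,T_N(f)]=O(h)$, the maps $T^p_N$
also satisfy Eq.~\eqref{toeplitz}. The following is proved in \cite{haw2} and is
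a case of \cite[Thm.~1]{haw1}.

\begin{theorem}[Hawkins]\label{index}
If $\M$ is K\"ahler, then for all large $N$,
\[
\dim\Hi^p_N=\int_\M \ch p\wedge\td T\M\wedge e^{N\omega/2\pi}.
\]
\end{theorem}

For $N<0$, define $\Hi^p_N$ and $T^p_N$ to be the complex conjugates of
$\Hi^p_{|N|}$ and $T^p_{|N|}$. Then Eq.~\eqref{toeplitz} still holds, with
$h=1/N$.

\section{Dirac Quantization}
Let $\hbar$ run through a positive sequence tending to $0$. A \emph{Dirac
quantization} of $\M$ gives, for each $\hbar$, a Hilbert space $\Hi$ of finite
dimension $d>0$ and a continuous linear map $Q$ from real smooth functions to
Hermitian operators on $\Hi$. For each $f$ and $g$, it must satisfy $Q(f)=O(1)$
and Eq.~\eqref{dirac} in operator norm. The dependence on $\hbar$ is suppressed
in the notation.

Poisson brackets have mean zero, so $f\mapsto Q(f-\bar f)$ is also a Dirac
quantization. I will therefore normalize
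\[
Q(1)=0.
\]
The customary $Q(1)=1$ is restored by adding $\bar f$ to $Q(f)$.

I write $a\lesssim b$ for $a=O(b)$; all estimates concern sufficiently small
$\hbar$. By the Banach--Steinhaus theorem, an $O$-estimate that is linear in each
of several smooth functions holds with a constant proportional to the product of
their $\C^c$ norms, for some $c$. The letter $c$ always denotes such an integer,
and may grow from line to line.

Let $\delta_g:=\frac i\hbar[Q(g),\,\cdot\,]$, so that
$\delta_gQ(f)=Q(\{g,f\})+O(\hbar)$. Let $\phi_\tau$ be the flow of $g$, with
$\partial_\tau(f\circ\phi_\tau)=\{g,f\circ\phi_\tau\}$. Differentiating
$e^{-\tau\delta_g}Q(f\circ\phi_\tau)$ gives, for bounded $\tau$,
\begin{equation}
e^{\tau\delta_g}Q(f)=Q(f\circ\phi_\tau)+O(\hbar).
\label{egorov}
\end{equation}

Modulo sequences tending to zero, the $Q(f)$ generate a separable, commutative,
unital $\mathrm C^*$-algebra. Each character of it defines a distribution $\mu$
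on $\M$, which I call a \emph{classical state}. Let $X$ be the compact set of
these. By Eq.~\eqref{egorov}, $X$ is invariant under Hamiltonian flows, and
\begin{equation}
|\mu(f\circ\phi_\tau)|\le\limsup\norm{Q(f)}\quad\text{for all }\tau.
\label{bounded}
\end{equation}

Any character $\chi$ of a separable commutative algebra of this kind is
\emph{represented by vectors}. That is, along a subsequence there are unit
vectors $\psi$ with $A\psi=\chi(A)\psi+o(1)$ for each $A$ in the algebra. Indeed,
for Hermitian $A_j$ the finite sums $\sum(A_j-\chi(A_j))^2$ are not invertible,
and a diagonal argument applies.

Call $Q$ \emph{nondegenerate} if $0\notin X$. Equivalently, there are finitely
many functions with $\sum Q(f_j)^2\ge1$ for small $\hbar$. Some such condition is
needed for a classification, because every continuous linear map with
$Q(f)=O(\hbar)$ satisfies Eq.~\eqref{dirac}.

The basic examples act on $\Hi_{N_1}\otimes\dots\otimes\Hi_{N_k}$ by
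\begin{equation}
Q(f)=\sum_{j=1}^k \hbar N_j\;1\otimes\dots\otimes T_{N_j}(f-\bar f)
\otimes\dots\otimes1,
\label{example}
\end{equation}
where $|N_j|\to\infty$ and $\hbar N_j\to t_j$. Their classical states are
\begin{equation}
\mu(f)=\sum_{j=1}^k t_j\bigl(f(x_j)-\bar f\bigr),\qquad x_j\in\M.
\label{points}
\end{equation}

\section{Counting States}
\label{counting}
Let $A=(A_1,\dots,A_{2m})$ be Hermitian matrices on $\Hi$ with
$\norm{[A_j,A_k]}\le C_0h$. For $\xi,a\in\R^{2m}$, define
\begin{gather*}
E_\xi:=e^{i\xi\cdot A/\sqrt h},\qquad
P_a:=(2\pi)^{-m}\int e^{-|\xi|^2/4}e^{-i\xi\cdot a/\sqrt h}E_\xi\,d\xi,\\
(W\psi)(a):=(2\pi h)^{-m/2}P_a\psi .
\end{gather*}
By Plancherel's theorem, $W:\Hi\to L^2(\R^{2m};\Hi)$ is an isometry. Duhamel's
formula gives $\partial_{\xi_j}E_\xi=ih^{-1/2}A_jE_\xi+O(|\xi|)$, and
$\norm{[G,E_\xi]}\le h^{-1/2}\norm{[G,\xi\cdot A]}$ for any $G$. Integration by
parts and Plancherel's theorem then give
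\begin{equation}
\begin{gathered}
a_jW-A_jW=O(\sqrt h),\qquad a_jW-WA_j=O(\sqrt h),\\
\norm{GW-WG}\lesssim h^{-1/2}\max_j\norm{[G,A_j]}.
\end{gathered}
\label{West}
\end{equation}
The constants depend only on $m$ and $C_0$. The same estimates hold for each
$P_a$ in place of $W$.

Write $\norm{(A-a)\psi}^2:=\sum_j\norm{(A_j-a_j)\psi}^2$ and
$\ev G_\psi:=\ev{\psi,G\psi}$.

\begin{lemma}\label{count}
Let $h=1$, let $\Hi_0\subset\Hi$ be a subspace, and let $\Omega\subset\R^{2m}$
be open. Suppose that for each $a\in\Omega$ there is a unit vector $\psi_a$,
within $\frac14$ of $\Hi_0$, with $\norm{(A-a)\psi_a}\le K$. Then
$\dim\Hi_0\gtrsim\Vol\Omega$, with a constant depending only on $m$, $C_0$ and
$K$.
\end{lemma}
\begin{proof}
By Eq.~\eqref{West}, $W\psi_a$ has norm at least $\frac34$ on a ball of fixed
radius about $a$. So $W|_{\Hi_0}$, followed by restriction to that ball, has norm
at least $\frac12$. There are $\gtrsim\Vol\Omega$ disjoint balls of this kind,
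and the squared Hilbert--Schmidt norm of $W|_{\Hi_0}$ is $\dim\Hi_0$.
\end{proof}

The next lemma produces the vectors $\psi_a$. The operator $G$ is a penalty which
keeps the state where the commutators are known.

\begin{lemma}\label{steer}
Given $C_0$ and an invertible real $2m\times2m$ matrix $B$, there are
$\kappa,K>0$ with the following property. Let $A$ be as above, and put
$\hat B_{jk}:=\frac ih[A_j,A_k]$. Let $G\ge0$ and $\gamma>0$. Suppose that
$\norm{[A_j,G]}\le\kappa h$, and that
$\norm{(\hat B_{jk}-B_{jk})\psi}\le\kappa$ for all unit vectors with
$\ev G_\psi\le\gamma$. If the minimum over unit vectors of
\[
\Phi(\psi):=\norm{(A-a)\psi}+\ev G_\psi
\]
is at most $\gamma-K\sqrt h$, then any minimizer satisfies
$\norm{(A-a)\psi}\le K\sqrt h$.
\end{lemma}
\begin{proof}
Let $\psi$ be a minimizer and put $\Delta:=\norm{(A-a)\psi}$. Give
$b\in\R^{2m}$ the probability density $\norm{(W\psi)(b)}^2$, and let $\psi_b$ be
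the normalization of $(W\psi)(b)$. Take $\kappa\le1$. By Eq.~\eqref{West}, the
means of $|b-a|$, $\norm{(A-b)\psi_b}$ and $\ev G_{\psi_b}$ exceed $\Delta$, $0$
and $\ev G_\psi$ by at most $O(\sqrt h)$. So, for a suitable $K$ and some $b$,
\begin{equation}
\tfrac12|b-a|+\norm{(A-b)\psi_b}+\ev G_{\psi_b}
\le\tfrac12\Delta+\ev G_\psi+\tfrac12K\sqrt h\le\gamma .
\label{measure}
\end{equation}
Solve $\sum_jv_jB_{jk}=a_k-b_k$, and let
$\psi^\tau:=e^{-i\tau v\cdot A/h}\psi_b$ for $0\le\tau\le1$. If $\kappa$ is
small, $\ev G_{\psi^\tau}$ changes by at most $\frac14|b-a|$, so it stays below
$\gamma$. Also,
\begin{multline*}
e^{iv\cdot A/h}(A_k-a_k)\psi^1\\
=(A_k-b_k)\psi_b+\int_0^1 e^{i\tau v\cdot A/h}
\sum_jv_j(\hat B_{jk}-B_{jk})\psi^\tau\,d\tau .
\end{multline*}
For small $\kappa$, this gives
$\norm{(A-a)\psi^1}\le\norm{(A-b)\psi_b}+\frac14|b-a|$. Hence $\Phi(\psi^1)$ is
at most the left side of Eq.~\eqref{measure}. Minimality now gives
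$\Delta\le\frac12\Delta+\frac12K\sqrt h$.
\end{proof}

By the \emph{rank} of a distribution $\nu$ on an open set, I mean the rank of the
form $\nu(\{f,g\})$ on functions compactly supported in that set.

\begin{lemma}\label{rank}
Let $Q$ be a Dirac quantization, and let $\mu$ be a classical state of rank at
least $2m$, represented by vectors $\psi$ along a subsequence. Let $\Xi$ be a
bounded Hermitian sequence with $[\Xi,Q(f)]=O(\hbar)$ for all $f$, and with
$\Xi\psi=\psi+o(1)$. Then the range of $\Xi$ has dimension $\gtrsim\hbar^{-m}$
along that subsequence. In particular, $d\gtrsim\hbar^{-m}$ there.
\end{lemma}
\begin{proof}
Choose $f_1,\dots,f_{2m}$ so that $B_{jk}:=\mu(\{f_j,f_k\})$ is invertible. Apply
Lemma~\ref{steer} with $A_j=Q(f_j)$, $h=\hbar$, and
\[
G=\lambda\Bigl[(\Xi-1)^2+\sum_{j,k}\bigl(Q(\{f_j,f_k\})-B_{jk}\bigr)^2\Bigr].
\]
Its hypotheses hold for small fixed $\lambda$ and small fixed
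$\gamma\le\lambda/16$. If $a$ is within $\gamma/2$ of $(\mu(f_j))_j$, then
$\Phi(\psi)\le\gamma/2+o(1)$. The minimizer $\psi_a$ has
$\norm{(\Xi-1)\psi_a}\le\frac14$. Now apply Lemma~\ref{count} to $A/\sqrt\hbar$.
\end{proof}

\begin{lemma}\label{jets}
Let $\nu$ be a distribution on a connected open set $U\subset\M$.
\begin{enumerate}
\item[(a)] If $\nu$ has finite rank, then it is a multiple of the Liouville
measure plus a finitely supported distribution.
\item[(b)] Suppose that $\nu$ has this form, and let $x\in U$ and $j\ge1$.
Suppose that $\nu(f\circ\phi_\tau)$ is bounded in $\tau$ whenever
$f\in\g\cap\C_c^\infty(U)$ vanishes to order $j$ at $x$ and $\phi_\tau$ is a flow
which fixes $x$ and is generated in $\C^\infty_c(U)$. Then the part of $\nu$
supported at $x$ has order less than $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the rank on a Darboux ball is zero, then taking $g$ to be a cut-off coordinate
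shows that $\nu$ has vanishing derivatives there. Disjoint balls are orthogonal
for the form, so $\nu$ is locally constant off a finite set. The complement of a
finite set in $U$ is connected. This proves (a).

Let $\nu_x$ be the part supported at $x$. Let $u$ be a linear form in Darboux
coordinates centred at $x$, and let $l\ge j$. Take $f\in\g$ and $g$ supported in a
small ball, such that near $x$ we have $f=u^l$ and $g$ is a quadratic form with
$\{g,u\}=u$. Then $\nu(f\circ\phi_\tau)=e^{l\tau}\nu_x(u^l)$, so $\nu_x(u^l)=0$.
The powers $u^l$ span the homogeneous polynomials of degree $l$.
\end{proof}

\begin{theorem}\label{particles}
If a Dirac quantization has $d=o(\hbar^{-(k+1)n})$, then every classical state
is of the form \eqref{points}, with at most $k$ points and real weights.
\end{theorem}
\begin{proof}
By Lemma~\ref{rank}, a classical state $\mu$ has rank less than $2(k+1)n$. By
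Eq.~\eqref{bounded} and Lemma~\ref{jets} with $j=1$, it is a multiple of the
Liouville measure plus finitely many point masses. Each of these contributes $2n$
to the rank. The multiple is fixed by $\mu(1)=0$.
\end{proof}

The example \eqref{example} with $k+1$ factors shows that $o$ cannot be replaced
by $O$.

\section{The Product}
In this section $Q$ is nondegenerate and $d=o(\hbar^{-2n})$. By
Thm.~\ref{particles}, each classical state is $f\mapsto t\,(f(x)-\bar f)$ for
some $(x,t)$ in
\[
S:=\M\times(\R\smallsetminus0).
\]
Regard $X$ as a subset of $S$. Lemma~\ref{rank}, applied to arbitrary
subsequences, shows that $d\gtrsim\hbar^{-n}$.

I will need the Weyl calculus. For a tuple $f=(f_1,\dots,f_q)$ and a function
$F(y)=\int\hat F(\xi)e^{i\xi\cdot y}d\xi$ in $\C_c^\infty(\R^q)$, put
$F(Qf):=\int\hat F(\xi)e^{iQ(\xi\cdot f)}d\xi$. Modulo $o(1)$, this is the
function $F(\mu(f))$ on $X$. By Duhamel's formula, the map $F\mapsto F(Qf)$ is
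multiplicative modulo $O(\hbar)$, and
\begin{equation}
\begin{gathered}
\delta_g\,F(Qf)=\sum_j(\partial_jF)(Qf)\,Q(\{g,f_j\})+O(\hbar),\\
e^{\tau\delta_g}F(Qf)=F(Q(f\circ\phi_\tau))+O(\hbar).
\end{gathered}
\label{chain}
\end{equation}
If $\chi=1$ on the image of $X$ in $\R^q$, then $\chi(Qf)$ is boundedly
invertible. Multiplying by such an operator shows that, modulo $O(\hbar)$, $F(Qf)$
depends only on the values of $F$ near that image. It also shows that $1$ and
$y_j$ give $1$ and $Q(f_j)$, and that redundant variables may be added to the
tuple.

Choose a finite-dimensional subspace of $\g$ which realizes every $1$-jet at each
point and every pair of values at each pair of distinct points. This is possible
by compactness. For a basis $e=(e_1,\dots,e_q)$, the map $(x,t)\mapsto t\,e(x)$
embeds $S$ in $\R^q$. Let $\pr$ be a tubular retraction onto $S$. Using a fixed
cut-off near $X$, define, for $a\in\C^\infty(S)$,
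\begin{gather*}
\Op(a):=(a\circ\pr)(Qe),\qquad Z:=\Op(t),\\
D(f):=Q(f)-\Op\bigl(t(f-\bar f)\bigr).
\end{gather*}
The operator $Z$ is Hermitian, bounded and boundedly invertible; it measures the
weight of the particle. Since $\Op$ is multiplicative modulo $O(\hbar)$, the
problem is to estimate the \emph{defect} $D$. So far we know only that
$D(f)=o(1)$.

Suppose that $F(\mu(f))$ vanishes for $\mu\in S$ near $X$. Add $e$ to the tuple,
and expand $F$ by Taylor's formula about the point of $S$ given by $\pr$. This
yields
\begin{equation}
F(Qf)=\sum_j\Op(\partial_jF|_S)\,D(f_j)
+O\bigl(\hbar+\max_j\norm{D(f_j)}^2\bigr).
\label{linear}
\end{equation}

For large $s$, put
\[
\eta_s:=\hbar+\sup\{\norm{D(f)}:\norm f_s\le1\}.
\]
In what follows the implied constants may depend on $s$, but $c$ does not. The
Taylor expansion of one order less gives $F(Qe)=\Op(F|_S)+O(\eta_s\norm F_c)$ for
any $F$. Write $a_{,j}:=\partial_j(a\circ\pr)|_S$, which at each point is a
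linear function of $da$. The chain rule says that
$\sum_ja_{,j}\,t\{g,e_j\}=\{g,a\}$. So Eq.~\eqref{chain} gives
\begin{equation}
\delta_g\Op(a)=\Op(\{g,a\})+\sum_j\Op(a_{,j})D(\{g,e_j\})
+O(\eta_s\norm a_c\norm g_c).
\label{dOp}
\end{equation}
Hence, for $f\in\g$,
\begin{equation}
\delta_gD(f)=D(\{g,f\})-\sum_j\Op\bigl((tf)_{,j}\bigr)D(\{g,e_j\})
+O(\eta_s\norm f_c\norm g_c).
\label{dD}
\end{equation}

Before magnifying the defect, it is necessary to know that it cannot escape to
high frequencies.

\begin{lemma}\label{finite}
There are an integer $s$ and finitely many $f_i\in\g$ such that
$\eta_s\lesssim\hbar+\max_i\norm{D(f_i)}$.
\end{lemma}
\begin{proof}
It suffices to prove, for large even $s$, that
\begin{equation}
\eta_{s/2+c}\lesssim\eta_s .
\label{gain}
\end{equation}
Indeed, take $s>s/2+c$. The unit ball of $\norm\cdot_s$ has a finite
$\varepsilon$-net $\{f_i\}$ for $\norm\cdot_{s/2+c}$, so
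$\eta_s\le\hbar+\max\norm{D(f_i)}+\varepsilon\eta_{s/2+c}$. For small
$\varepsilon$, the last term is at most $\eta_s/2$. The means of the $f_i$ are
irrelevant.

For $k(x,y)=\sum_ia_i(x)f_i(y)$, put $D[k]:=\sum_i\Op(a_i)D(f_i)$. This extends
continuously to $\C^\infty(\M\times\M)$. Brackets, Hamiltonian vector fields and
divergences will be taken in $y$. Call $k$ \emph{conormal} if the sum is finite,
each $f_i\in\g$, and $k(x,\cdot\,)$ vanishes to second order at $x$ for every
$x$. Then $\sum_ia_i\,(tf_i)_{,j}=0$ on $S$. So, for a fixed conormal $k$,
Eq.~\eqref{dD} gives
\[
\norm{D[k]}\lesssim\eta_s,\qquad
\norm{\delta_gD[k]-D[\{g,k\}]}\lesssim\eta_s\norm g_c .
\]

Let $g$ be a real, normalized eigenfunction of a Laplacian on $\M$, with
eigenvalue at most $\lambda^2$, where $\lambda\ge1$. Then
$\norm g_j\lesssim\lambda^{j+c}$ for each $j$, and Eq.~\eqref{dD} gives
$\norm{\delta_gD[\{g,k\}]}\lesssim\eta_s\lambda^{s+c}$. Since $e^{\tau\delta_g}$
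is isometric, integrating $e^{\sigma\delta_g}\delta_gA$ over
$0\le\sigma\le\tau$ gives Landau's inequality in the form
\[
\norm B\le\norm{\delta_gA-B}+\tfrac2\tau\norm A+\tfrac\tau2\norm{\delta_gB}.
\]
Take $A=D[k]$, $B=D[\{g,k\}]$ and $\tau=\lambda^{-s/2}$. The result is
$\norm{D[\{g,k\}]}\lesssim\eta_s\lambda^{s/2+c}$.

Now expand any $g\in\C^\infty(\M\times\M)$ in products of eigenfunctions. A
factor $a(x)$ comes out of $D[\,\cdot\,]$ as $\Op(a)$, modulo $O(\hbar)$. The
number of eigenvalues grows polynomially, so
\begin{equation}
\norm{D[\{g,k\}]}\lesssim\eta_s\norm g_{s/2+c}.
\label{conormal}
\end{equation}

It remains to write each $f\in\g$ as a finite sum
\begin{equation}
f(y)=\sum_\alpha\{g_\alpha,k_\alpha\}(x,y)+\sum_ib_i(x)f'_i(y).
\label{decomp}
\end{equation}
Here the $k_\alpha$ are to be fixed and conormal, the $f_i'$ fixed, and the
$\C^j$ norms of $g_\alpha$ and $b_i$ are to be $\lesssim\norm f_{j+c}$. Applying
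$D[\,\cdot\,]$ and Eq.~\eqref{conormal} will then prove Eq.~\eqref{gain}.

Solve a Poisson equation to write $f=\Div v$. Using a partition of unity in $x$,
subtract from $v(y)$ its Taylor polynomial of degree $2n$ at $x$, cut off in $y$.
This gives
\[
v(y)=\sum_ib_i(x)v_i(y)+w(x,y),
\]
where the $v_i$ are fixed and $w$ vanishes to order $2n+1$ on the diagonal. Let
$X_k$ denote the Hamiltonian vector field of $k$. Since
$\Div(gX_k)=\pm\{g,k\}$, it is enough to write
$w=\sum g_\alpha X_{k_\alpha}$. This problem is local on $\M\times\M$.

Near a point off the diagonal, there are conormal kernels which agree with the
coordinates $y_j$, and their fields form a frame. Near a point of the diagonal,
use Darboux coordinates and put $z=y-x$. There are conormal kernels which agree
locally with the $z_iz_j$. (In both cases, cut off in $x$ and correct the means
in $y$ far away.) By Taylor's formula, $w$ is a combination of the fields
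$z_i^2X_{z_j}$, and
\[
z_i^2X_{z_j}=z_iX_{z_iz_j}-\tfrac12z_jX_{z_i^2}.
\]
Each of these steps loses a fixed number of derivatives. This proves
Eq.~\eqref{decomp}.
\end{proof}

\begin{theorem}\label{product.thm}
Let $Q$ be a nondegenerate Dirac quantization with $d=o(\hbar^{-2n})$. Then
$D(f)=O(\hbar^2d^{1/n})$. Consequently, $\tilde Q(f):=Q(f)+\bar fZ$ satisfies
\[
\tilde Q(f)\,\tilde Q(g)=Z\,\tilde Q(fg)+O\bigl(\hbar^2d^{1/n}\bigr).
\]
\end{theorem}
\begin{proof}
Note that $\hbar\lesssim\hbar^2d^{1/n}$ and $\tilde Q(f)=\Op(tf)+D(f)$. So the
second statement follows from the first.

Put $\eta:=\max_i\norm{D(f_i)}$, with the $f_i$ of Lemma~\ref{finite}. Suppose
that $\eta/\hbar^2d^{1/n}\to\infty$ along a subsequence, and pass to it. Then both
$\eta$ and
\[
\hbar':=\hbar/\eta
\]
tend to $0$, and $\norm{D(f)}\lesssim\eta\norm f_s$.

By Eq.~\eqref{dD}, $[Q(g),D(f)]=O(\hbar\eta)$. The same bound follows for
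$[\Op(a),D(f)]$, and so $[D(g),D(f)]=o(\eta^2)$. Therefore the $Q(f)$ and the
$D(f)/\eta$ together generate a commutative $\mathrm C^*$-algebra modulo $o(1)$.
Choose a character which is nonzero on some $D(f_i)/\eta$. Its values on the
$Q(f)$ are a classical state $\mu=(x,t)$. Its values on the $D(f)/\eta$ are a
distribution $\nu\neq0$.

\emph{The defect contains a second particle.} Let $\mathfrak m\subset\g$ be the
functions vanishing to second order at $x$. For $f\in\g$, we have
$D(f)=F(Qf,Qe)+O(\hbar)$, where $F(y_0,y):=y_0-(tf)(\pr y)$. This $F$ vanishes on
$S$, so Eq.~\eqref{linear} gives
\[
\nu(f)=\nu(f'),\qquad f':=f-\sum_j(tf)_{,j}(x,t)\,e_j .
\]
Differentiating $F|_S=0$ shows that $d(tf')=0$ at $(x,t)$, which means
$f'\in\mathfrak m$. Thus $\nu$ is not zero on $\mathfrak m$.

Now let $f\in\mathfrak m$, and let the flow $\phi_\tau$ of $g$ fix $x$. By
Eq.~\eqref{chain},
\[
e^{\tau\delta_g}D(f)=F\bigl(Q(f\circ\phi_\tau),Q(e\circ\phi_\tau)\bigr)
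+O(\hbar).
\]
Equation~\eqref{linear} applies to this, because $S$ and $X$ are invariant. Since
$\mu$ is fixed and $(tf)_{,j}(x,t)=0$, the character takes the value
$\nu(f\circ\phi_\tau)$ on $e^{\tau\delta_g}D(f)/\eta$. The norm of that operator
does not depend on $\tau$. Hence $\nu(f\circ\phi_\tau)$ is bounded in $\tau$.

Suppose that $\nu$ had rank less than $2n$ on $\M\smallsetminus x$.
Lemma~\ref{jets} with $j=1$ would make it a multiple of the Liouville measure
there. Lemma~\ref{jets} on $\M$, with $j=2$, would then make it vanish on
$\mathfrak m$. So its rank on $\M\smallsetminus x$ is at least $2n$.

Choose $y_1,\dots,y_{2n}$, supported away from $x$, such that
$B'_{jk}:=\nu(\{y_j,y_k\})$ is invertible. Subtracting multiples of a bump
function with separate support, we may take them in $\g$. Choose $\rho\in\g$,
with support disjoint from theirs, equal to $1/t$ near $x$. Choose
$x_1,\dots,x_{2n}$, supported in that neighbourhood of $x$, which are Darboux
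coordinates near $x$. Then $B_{jk}:=\mu(\{x_j,x_k\})$ is invertible.

For $f\in\g$ with support disjoint from that of $\rho$, put
\[
Y(f):=\frac{Q(\rho)Q(f)+Q(f)Q(\rho)}{2\eta}.
\]
By Eq.~\eqref{linear}, $Y(f)$ is bounded and the character takes the value
$\nu(f)$ on it. By Eq.~\eqref{dirac}, $[Q(\rho),Q(f)]=O(\hbar^2)$. It follows that
\begin{equation}
\begin{gathered}
[Y(f),Y(f')]=-i\hbar'\,Q(\rho)\,Y(\{f,f'\})+O(\hbar'^2),\\
[Q(g),Y(f)]=O(\hbar\hbar')\quad\text{for }g=\rho,\ x_j,\ \{x_j,x_k\}.
\end{gathered}
\label{two}
\end{equation}

\emph{The two particles need too much room.} Let $A_j:=Q(x_j)$ and
$A'_j:=Y(y_j)$, with values $a^0_j$ and $b^0_j$ under the character. Put
\begin{multline*}
G_0:=(Q(\rho)-1)^2+\sum_j(A'_j-b^0_j)^2\\
+\sum_{j,k}\bigl(Q(\{x_j,x_k\})-B_{jk}\bigr)^2
+\sum_{j,k}\bigl(Y(\{y_j,y_k\})-B'_{jk}\bigr)^2 .
\end{multline*}
Then $[A_j,G_0]=O(\hbar)$ and $[A_j',G_0]=O(\hbar')$. Pass to a subsequence on
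which the character is represented by vectors.

First apply Lemma~\ref{steer} to $A$, with $h=\hbar$ and with $G$ a small
multiple of $G_0$. For small fixed $r$ and all $|a-a^0|<r$, this gives a unit
vector $\psi_a$ with
\[
\norm{(A-a)\psi_a}\le K\sqrt\hbar,\qquad\ev{G_0}_{\psi_a}\lesssim r,
\]
where the constants do not depend on $r$.

Next apply Lemma~\ref{steer} to $A'$, with $h=\hbar'$ and
\[
G=\lambda\Bigl[G_0+\frac{\theta}{4K^2\hbar}\sum_j(A_j-a_j)^2\Bigr],
\qquad\gamma=\lambda\theta .
\]
By Eq.~\eqref{two}, its hypotheses hold for small fixed $\lambda$ and $\theta$,
uniformly in bounded $a$. If $r$ is small enough and $|b-b^0|<r$, then
$\norm{(A'-b)\psi_a}+\ev G_{\psi_a}\le\gamma/2$. We obtain unit vectors
$\psi_{a,b}$ with
\[
\norm{(A-a)\psi_{a,b}}\lesssim\sqrt\hbar,\qquad
\norm{(A'-b)\psi_{a,b}}\lesssim\sqrt{\hbar'} .
\]
The tuple $(A/\sqrt\hbar,A'/\sqrt{\hbar'})$ has bounded commutators. By
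Lemma~\ref{count},
\[
d\gtrsim(\hbar\hbar')^{-n}=(\eta/\hbar^2)^n,
\]
which is a contradiction.
\end{proof}

To see that the error is sharp, take two factors in Eq.~\eqref{example}, with
$N_1=1/\hbar$ and $1\ll N_2\ll N_1$. Then $\hbar^2d^{1/n}$ is comparable to
$\hbar N_2$. So is the norm of $Q(f)Q(g)$, for nonzero $f,g\in\g$ with disjoint
supports.

\section{Comparison}
\label{comparison}
Now let $\M$ be prequantizable. Let $N\to+\infty$ along a sequence, and put
$h=1/N$. A \emph{multiplicative quantization} is a bounded sequence of unital,
continuous, $*$-linear maps $R:\C^\infty(\M)\to\End\Hi$ which satisfy
Eq.~\eqref{toeplitz}. A bounded sequence of maps $U$ between the Hilbert spaces of
two of these is an \emph{intertwiner} if $R'(f)U-UR(f)=O(h)$ for all $f$. The
remaining task is to compare $R$ with $T_N$. This is the step carried out for the
sphere and torus in \cite{ikp}. The method here is a local version of von
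Neumann's proof of the uniqueness of the canonical commutation relations.

Fix a Darboux chart about $0$, and extend its coordinates $x_j$ smoothly to $\M$.
Fix a real function $\rho$ which equals $1$ on a ball $\mathcal B$ about $0$ and
is supported in the ball of twice that radius. Take $\mathcal B$ so small that
all the supports below stay well inside the chart. The variable $a$ will lie in
$\mathcal B$, and $\approx$ will mean equality up to $o(1)$, uniformly in $a$.

Construct $E_\xi$, $P_a$ and $W$ from $A_j=R(x_j)$, as in Sec.~\ref{counting}.
Let $\ell_b$ be the linear combination of the $x_j$ with $\{\ell_b,x_j\}=-b_j$ in
the chart. Put $V_b:=e^{iR(\ell_b)/h}$ and
$\delta_b:=\frac ih[R(\ell_b),\,\cdot\,]$. Let $\partial_b$ be differentiation
of $a$ in the direction $b$.

Say that a bounded sequence $\Psi$, of vectors or operators, is \emph{local} if
$R(g)\Psi=O(h)$ for all $g$ vanishing on some small closed ball about $0$. Thus
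$R(\rho)$ is local. If $\Psi$ is local, then so is $V_a\Psi$, by
Eq.~\eqref{egorov}. So are $E_\xi\Psi$ and $P_a\Psi$, because
\[
E_\xi R(g)E_\xi^*=R(g)+\sqrt h\,R(\{\xi\cdot x,g\})+O(h).
\]
Here and below, the constants are polynomial in $\xi$. When $R(f)$ acts on a
local sequence, only the values of $f$ in the chart matter, up to $O(h)$.
Duhamel's formula and Eq.~\eqref{egorov} therefore give, for local $\Psi$,
\begin{align}
E_\xi E_\zeta\Psi&=e^{i\{\xi\cdot x,\zeta\cdot x\}(0)/2}E_{\xi+\zeta}\Psi
 +O(\sqrt h),\label{ccr}\\
V_aE_\xi V_a^*\Psi&=e^{-i\xi\cdot a/\sqrt h}E_\xi\Psi+O(\sqrt h),\label{shift}\\
(\delta_bE_\xi)\Psi&=-ih^{-1/2}(\xi\cdot b)E_\xi\Psi+O(\sqrt h),\label{dE}\\
(\partial_bV_a)\Psi&=\tfrac ih\bigl(R(\ell_b)-\tfrac12\ell_b(a)\bigr)V_a\Psi+O(1)
 \label{dV}\\
&=\tfrac ihV_a\bigl(R(\ell_b)+\tfrac12\ell_b(a)\bigr)\Psi+O(1).\notag
\end{align}

Put $\Gamma:=P_0R(\rho)$. Since $P_0A_j\approx0$, we have
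$P_0R(f)\approx f(0)\Gamma$ for $f$ supported in the chart. Equation~\eqref{ccr}
and von Neumann's Gaussian integral give
$P_0E_\xi P_0\Psi\approx e^{-|\xi|^2/4}P_0\Psi$. Hence
$\Gamma\approx\Gamma^*\approx\Gamma^2$, and Eq.~\eqref{shift} gives
\[
P_aR(\rho)\approx\Gamma_a:=V_a\Gamma V_a^* .
\]
Let $a'=a+\sqrt h\,b$, with $b$ bounded. Differentiating
$V_{a+\tau\sqrt hb}V_{(1-\tau)\sqrt hb}\Psi$ in $\tau$, by Eq.~\eqref{dV}, shows
that $V_a^*V_{a'}\Psi\approx e^{i\ell_b(a)/2\sqrt h}V_{\sqrt hb}\Psi$. The
operator $V_{\sqrt hb}$ is one of the $E_\xi$, so
\begin{equation}
\Gamma V_a^*V_{a'}\Gamma\approx\gamma(a,a')\,\Gamma,
\label{overlap}
\end{equation}
where the scalar $\gamma(a,a')$ is the same for every multiplicative
quantization.

Put $\Wt:=WR(\rho)$. Multiplicativity gives
$e^{i\xi\cdot A}=R(e^{i\xi\cdot x})+O(h)$, and hence $F(A)=R(F\circ x)+O(h)$ in
the Weyl calculus. Together with Eqs.~\eqref{West} and \eqref{dE} and
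Plancherel's theorem, this gives
\begin{equation}
\Wt^*u\Wt\approx R(u),\qquad(\delta_b-\partial_b)\Wt=O(1),
\label{Wt}
\end{equation}
for $u\in\C_c^\infty(\mathcal B)$. On $\mathcal B\times\mathcal B$, the integral
kernel of $\Wt\Wt^*$ is $(2\pi h)^{-n}(\Gamma_a\Gamma_{a'}+o(1))$.

The following \emph{kernel test} turns such pointwise information into norm
estimates. Suppose that a bounded sequence of integral operators commutes with
the $a_j$ up to $O(\sqrt h)$. Suppose also that, for each $l$, its kernel is
$o(h^{-n})$ uniformly for $|a-a'|\le l\sqrt h$. Then it tends to zero in norm. To
see this, average its conjugates by $e^{i\zeta\cdot a/l\sqrt h}$ against a
probability density in $\zeta$ with finite first moment and compactly supported
Fourier transform. This changes the operator by $O(1/l)$ and confines its kernel
to $|a-a'|\lesssim l\sqrt h$, after which Schur's test applies.

\begin{lemma}\label{unique}
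Let $R$ be a multiplicative quantization with $\dim\Hi=O(N^n)$. There is a finite
set of smooth projections such that, for each large $N$, $R$ is unitarily
equivalent to $T^p_N+O(h)$ for some $p$ in the set.
\end{lemma}
\begin{proof}
Use primes for the objects constructed from $T_N$. Let
$u\in\C^\infty_c(\mathcal B)$ be real and nonzero.

\emph{The Toeplitz vacuum is simple.} The operator $\Gamma'$ is within $o(1)$ of
a projection. If that projection were zero along a subsequence, the kernel test
would give $u\Wt'\Wt'^*u\approx0$. Then $T_N(u^2)\approx0$, contrary to
Eq.~\eqref{weyl}. On the other hand, Eqs.~\eqref{weyl} and \eqref{Wt} give
\[
\int u(a)^2\,\norm{P_a'T_N(\rho)}^2_{\mathrm{HS}}\,da
=(2\pi h)^n\tr\bigl(\Wt'^*u^2\Wt'\bigr)\approx\int u^2 .
\]
So the rank cannot be $2$ or more. Thus $\Gamma'\approx\psi\psi^*$ for a local
unit vector $\psi$. Put $\psi_a:=V_a'\psi$.

\emph{Embedding $\Hi$.} Define
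$\Lambda_a:=\psi_a\otimes(V_a\Gamma)^*:\Hi\to\Hi_N\otimes\Hi$, and
\[
U:=(\Wt'^*\otimes1)\,u\Lambda\,\Wt .
\]
Let $T_N$ act on the first factor of $\Hi_N\otimes\Hi$. On maps into this space,
$\delta_b$ is taken with $T_N$ on the left and $R$ on the right. When
Eq.~\eqref{dV} is applied to $\Lambda_a$, the scalar terms cancel, so
$(\delta_b-\partial_b)\Lambda_a=O(1)$. With Eq.~\eqref{Wt}, integration by parts
in $a$ gives $\delta_bU=O(1)$. So $U$ intertwines the $x_j$, and hence the
functions $F\circ x$. Both $T_N(g)U$ and $UR(g)$ are $O(h)$ if $g\rho=0$.
Therefore $U$ is an intertwiner.

For $|a-a'|\lesssim\sqrt h$, Eq.~\eqref{overlap} for the two quantizations gives
\[
\Lambda_a^*\Gamma'_a\Gamma'_{a'}\Lambda_{a'}
\approx\gamma(a,a')V_a\Gamma V_{a'}^*\approx\Gamma_a\Gamma_{a'} .
\]
By the kernel test, $u\Lambda^*\Wt'\Wt'^*\Lambda u\approx u\Wt\Wt^*u$. So
$U^*U\approx(\Wt^*u\Wt)^2\approx R(u^2)$.

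Cover $\M$ by finitely many such balls, with $\sum u_\alpha^2=1$. Together, the
$U_\alpha$ form an intertwiner $J:\Hi\to\Hi_N\otimes\Ki$ with $J^*J\approx1$,
where $\Ki$ is a sum of copies of $\Hi$. Replace $J$ by $J(J^*J)^{-1/2}$, which is
an isometric intertwiner. The projection $\Theta:=JJ^*$ commutes with each
$T_N(f)$ up to $O(h)$.

\emph{The image is a quantized bundle.} Consider bounded, uniformly Lipschitz
functions $q$ with values in $\End\Ki$. Such a function is uniformly approximated
by sums $\sum\chi_i\,q(z_i)$, where the points $z_i$ and the smooth partition of
unity $\chi_i$ do not depend on $N$. So the relations
\[
T_N(q)T_N(q')\approx T_N(qq'),\qquad
T_N(q)(\psi_a\otimes1)\approx\psi_a\otimes q(a)
\]
extend from smooth scalar functions to these, whatever the dimension of $\Ki$.
The same is true of $\Wt'^*q\Wt'\approx T_N(q)$, for $q$ supported in the support
of $u$.

Put $\sigma(a):=(\psi_a\otimes1)^*\Theta(\psi_a\otimes1)$. By Eq.~\eqref{dV} and
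$\delta_b\Theta=O(1)$, this is uniformly Lipschitz. Since
$[\Theta,P'_aT_N(\rho)]\approx0$, we have
\[
\Theta\Gamma'_a\approx\Gamma'_a\Theta\Gamma'_a\approx\sigma(a)\Gamma_a' .
\]
The kernel test gives $u(\Theta-\sigma)\Wt'\Wt'^*u\approx0$. Compress this by
$\Wt'$, which commutes with $\Theta$ up to $o(1)$ by Eq.~\eqref{West}. The result
is $\Theta T_N(u^2)\approx T_N(u^2\sigma)$. Summing over the cover,
$\Theta\approx T_N(q)$ with $q:=\sum u_\alpha^2\sigma_\alpha$. Testing
$\Theta^2=\Theta$ on the $\psi_a$ shows that $q^2\approx q$. After a change by
$o(1)$, we may suppose that $q$ is a uniformly Lipschitz projection.

Its rank $r$ is bounded. Indeed, fix a ball, about a point $z$, on which
$\norm{q-q(z)}\le\frac14$. Fix a function $0\le v\le1$ supported there, with
$\int(2v^2-v)>0$. By Eq.~\eqref{weyl}, the spectral subspace $\mathcal E$ on which
$T_N(v)>\frac12$ has dimension $\gtrsim N^n$. We also have
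\[
\norm{(1-\Theta)(T_N(v)\otimes q(z))}\le\tfrac14+o(1).
\]
So $\Theta$ is injective on $\mathcal E\otimes q(z)\Ki$, and
$rN^n\lesssim\dim\Hi$.

The ranges of $q$ at the points of a fixed fine net span a subspace of bounded
dimension. Enlarging $\Ki$ if necessary, place it in a copy of a fixed $\co^m$.
Compression to $\co^m$ changes $q$ by an amount which is small with the mesh of
the net. By the Arzel\`a--Ascoli theorem, $q$ is then within $\frac14$ of one of
finitely many smooth projections $p\in M_m[\C^\infty(\M)]$. Thus
$\norm{\Theta-\tilde p}\le\frac14+o(1)$. It follows that
$\tilde pJ:\Hi\to\Hi_N^p$ is a boundedly invertible intertwiner. Its polar part
is the required unitary.
\end{proof}

\begin{theorem}\label{main.thm}
Let $\M$ be prequantizable, and let $Q$ be a nondegenerate Dirac quantization
with $d=O(\hbar^{-n})$. For all small $\hbar$ there is a unitary
$U:\Hi\to\bigoplus_j\Hi^{p_j}_{N_j}$ such that, for every $f\in\g$,
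\[
U\,Q(f)\,U^*=\bigoplus_j\hbar N_j\,T^{p_j}_{N_j}(f)+O(\hbar).
\]
The number of summands is bounded, the $N_j$ are integers with $|\hbar N_j|$
bounded above and away from zero, and the $p_j$ belong to a fixed finite set of
nonzero smooth projections. Conversely, every such direct sum is a nondegenerate
Dirac quantization with $d=O(\hbar^{-n})$.
\end{theorem}
\begin{proof}
The converse follows from Eqs.~\eqref{toeplitz} and \eqref{weyl}. For the direct
statement, Thm.~\ref{product.thm} gives $D(f)=O(\hbar)$. Since $\{g,t\}=0$,
Eq.~\eqref{dOp} then gives
\[
[Z,Q(g)]=O(\hbar^2).
\]
So $\beta\bigl((Z-z)/\hbar\bigr)$ commutes with $Q(g)$ up to $O(\hbar)$,
uniformly for real $z$ and for $\beta$ in a bounded subset of $\C_c^\infty(\R)$.

Fix a real $\beta$ supported in $(-1,1)$, with $\beta(0)=1$. For each $\hbar$,
choose the eigenvalue $z$ of $Z$ for which $\Xi:=\beta((Z-z)/\hbar)$ has the least
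rank. Along every subsequence, the algebra generated by $\Xi$ and the $Q(f)$ has
a character equal to $1$ on $\Xi$. Its classical state has rank $2n$. By
Lemma~\ref{rank}, the rank of $\Xi$ is $\gtrsim\hbar^{-n}$.

Since $d=O(\hbar^{-n})$, only boundedly many eigenvalues of $Z$ can be $2\hbar$
apart from each other. Cut the spectrum at every gap longer than $\hbar$. This
leaves boundedly many clusters, each of diameter $O(\hbar)$. Their spectral
projections $\Pi_j$ are functions of $Z$ of the kind above, so
$[\Pi_j,Q(f)]=O(\hbar)$. Hence $Q=\bigoplus\Pi_jQ\Pi_j+O(\hbar)$, and each
$\Pi_jQ\Pi_j$ satisfies Eq.~\eqref{dirac}.

Choose integers $N_j$ with $Z\Pi_j=\hbar N_j\Pi_j+O(\hbar)$. On $\Pi_j\Hi$, put
\[
R_j(f):=\bar f+(\hbar N_j)^{-1}\,\Pi_jQ(f)\Pi_j .
\]
By Eq.~\eqref{dirac} and Thm.~\ref{product.thm}, $R_j$ satisfies
Eq.~\eqref{toeplitz} with $h=1/N_j$. Split the sequence of $\hbar$ into finitely
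many parts, on each of which the number of clusters and the signs of the $N_j$
are constant. Apply Lemma~\ref{unique} to $R_j$, or to its conjugate if $N_j<0$.
\end{proof}

\begin{corollary}
In Thm.~\ref{main.thm}, suppose that $\M$ is K\"ahler. Then, for all small
$\hbar$,
\[
d=\sum_j\int_\M\ch p_j\wedge\td T\M\wedge e^{|N_j|\omega/2\pi}.
\]
Suppose also that $\norm{Q(f)}\to\sup|f|$ for one nonzero $f\in\g$, and that
$d\le(1+o(1))(2\pi\hbar)^{-n}\Vol\M$. Then there is a single summand, its
projection defines a line bundle $L_0$, and $\hbar|N|\to1$. In this case
\[
d=\int_\M\hat A(T\M)\wedge e^{\theta},\qquad
\theta=\frac{|N|\,[\omega]}{2\pi}+c_1(L_0)+\tfrac12c_1(T\M).
\]
\end{corollary}
\begin{proof}
The first formula is Thm.~\ref{index}. The condition on norms forces
$\liminf\max_j|\hbar N_j|\ge1$. A summand of rank $r_j$ contributes
$(r_j|\hbar N_j|^n+o(1))(2\pi\hbar)^{-n}\Vol\M$ to $d$, and each $|\hbar N_j|$ is
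bounded away from zero. So there is room for only one summand, of rank one, with
$\hbar|N|\to1$. Finally, $\td T\M=\hat A(T\M)\wedge e^{c_1(T\M)/2}$.
\end{proof}

This $\theta$ is the class computed in \cite{haw1}, evaluated at Planck constant
$1/|N|$.

\end{document}
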